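\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{microtype,amssymb,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{situation}[theorem]{Situation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Bb}{\overline{B}}
\newcommand{\Tt}{\widetilde{T}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ev}{ev}

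\title[Variational Torelli]{A variational Torelli theorem for complete intersections of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(X\) be a smooth complex complete intersection of general type and of
dimension \(m\geq 3\), defined by any number of equations of degree at most
\(m\). We prove that \(X\) is determined by the cup product
\(\HH^1(T_X)\otimes \HH^{m,0}\to \HH^{m-1,1}\), with no genericity
assumption. The generic Torelli theorem follows for all these types. When the
canonical degree is at least the degree of each equation, we also recover the
automorphism group of \(X\) from the cup product. The proof deforms the tangent
bundle of \(X\) and keeps \(X\) fixed.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}
Let \(X\subset\PP^n\) be a smooth complex complete intersection of multidegree
\((d_1,\ldots,d_c)\), where \(2\leq d_1\leq\cdots\leq d_c\). Put
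\[
m=n-c,\qquad \kappa=d_1+\cdots+d_c-n-1,
\]
so that \(\dim X=m\) and \(\omega_X=\OO_X(\kappa)\). By the \emph{cup product
of \(X\)} we mean the map
\[
\HH^1(X,T_X)\otimes\HH^0(X,\omega_X)\longrightarrow\HH^1(X,\Omega_X^{m-1}),
\]
which is the first component of the differential of the period map. An
\emph{isomorphism of cup products} is a pair of isomorphisms between the
corresponding tensor factors which identifies the kernels.

Apart from a few types, a general \(X\) has no non-trivial linear
automorphisms; see Chen--Pan--Zhang~\cite{CPZ}, Lyu--Zhang~\cite{LZ} and
Cui~\cite{Cui}. The first two papers tie this fact to the faithfulness of the
action of automorphisms on cohomology. Faithfulness says that an isomorphism of
varieties is determined by its effect on cohomology. This paper concerns the
converse, the Torelli problem: when does an isomorphism in cohomology come from
an isomorphism of varieties?

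For hypersurfaces, Donagi~\cite{Donagi}, Cox--Green~\cite{CoxGreen} and
Voisin~\cite{Voisin} proved the generic Torelli theorem outside finitely many
cases. Less is known in higher codimension. The period map of complete
intersections of general type is an immersion, by Peters~\cite{Peters} and
Usui~\cite{Usui}. Terasoma~\cite{Terasoma} and Konno~\cite{Konno} extended
Donagi's method to certain types, and intersections of three quadrics were
treated by special methods~\cite{Debarre,Laszlo}. Our main result applies to
every smooth member and puts no bound on the codimension.

\begin{theorem}[= Theorem~\ref{theorem:variational}]
\label{theorem:main}
Let \(X,X'\subset\PP^n\) be smooth complete intersections of multidegree
\((d_1,\ldots,d_c)\), with \(m\geq3\) and \(\kappa\geq1\). Assume that
\[
d_c\leq m\qquad\text{or}\qquad\kappa\leq m.
\]
If the cup products of \(X\) and \(X'\) are isomorphic, then \(X\cong X'\).
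If moreover \(\kappa\geq d_c\), then every isomorphism of cup products is
induced, up to a scalar on each factor, by a unique isomorphism \(X\to X'\).
\end{theorem}

For instance, the theorem covers all smooth complete intersections of quadrics
and cubics that are of general type and of dimension at least three. It has the
following consequences.

\begin{theorem}[= Theorem~\ref{theorem:consequences}]
Let the type be as in Theorem~\ref{theorem:main}.
\begin{itemize}
\item If \(\kappa\geq d_c\), then for every smooth \(X\) the group \(\Aut(X)\)
is the stabilizer of the kernel of the cup product in
\(\mathrm{PGL}(\HH^1(T_X))\times\mathrm{PGL}(\HH^0(\omega_X))\).
\item A very general \(X\) is determined, among smooth complete intersections
of its type, by the Hodge structure \(\HH^m(X,\QQ)_{\mathrm{prim}}\).
\end{itemize}
\end{theorem}

In Section~\ref{sec:criterion} we reduce Theorem~\ref{theorem:main} to showing
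that certain quadrics through the canonical image of \(X'\) also vanish on the
canonical image of \(X\). Recovering a variety from such quadrics is a
classical strategy; see Carlson--Griffiths~\cite{CarlsonGriffiths} and
Green~\cite{Green}. The cup product gives the vanishing only modulo the maximal
minors of the Jacobian matrix of \(X\). The minors have degree \(\kappa+m+1\)
and the quadrics have degree \(2\kappa\). So the classical argument settles the
case \(\kappa\leq m\), which contains finitely many types in each dimension.

Section~\ref{sec:torelli} treats the case \(\kappa>m\). We keep \(X\) fixed and
deform its Jacobian matrix to a matrix that need not be a Jacobian. This amounts
to deforming the tangent bundle, as in the \((0,2)\) models of
physics~\cite{Witten}. We show that the polynomial structure coming from \(X'\)
follows the deformation, while its component on \(\HH^0(\omega_X)\) stays
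constant. Hence our quadrics vanish modulo the minors of the deformed matrix.
We then make that matrix drop rank at a general point of \(X\), and conclude
that the quadrics vanish at this point. The notion of polynomial structure and
the use of symmetrizers come from~\cite{Donagi,CoxGreen}. The idea of following
a Jacobian ring along special one-parameter families appears in~\cite{Voisin},
for deformations of the variety itself.

We do not settle the problem for all complete intersections of general type.
Surfaces are not covered, nor are the types with both \(d_c>m\) and
\(\kappa>m\); see Remark~\ref{remark:limits}.

\section{A criterion for reconstruction}
\label{sec:criterion}

\begin{situation}\label{situation:setup}
Assume \(m\geq3\) and \(\kappa\geq1\). Let \(S=\CC[x_0,\ldots,x_n]\), let
\(V=S_1\), and let \(\mm\) be the ideal generated by \(V\). Let \(X\) be a smooth
complete intersection with equations \(f_1,\ldots,f_c\). Put
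\(A=S/(f_1,\ldots,f_c)\) and \(N=\bigoplus_i\OO_X(d_i)\). We give the rings
\[
B=S[y_1,\ldots,y_c],\qquad \Bb=A[y_1,\ldots,y_c]
\]
the bigrading \(\deg x_a=(0,1)\), \(\deg y_i=(1,-d_i)\). Then
\(\Bb_{p,j}=\HH^0(X,\Sym^pN(j))\), and \(B_{p,j}=B_{1,0}B_{p-1,j}\) for
\(p\geq1\), \(j\geq0\). The Jacobian ring is
\[
R=\Bb/(J_0,\ldots,J_n),\qquad
J_a=\sum_i y_i\frac{\partial f_i}{\partial x_a}\in\Bb_{1,-1}.
\]
We have \(R_{0,j}=A_j\), and we call \(\sum_a x_aJ_a=0\) the \emph{Euler
syzygy}. By Lemma~\ref{lemma:jacobian} below, the cup product of \(X\) is the
multiplication \(R_{1,0}\otimes R_{0,\kappa}\to R_{1,\kappa}\).

Let \(X'\) be a second smooth complete intersection of the same type, and mark
the objects attached to it with a prime. Put \(U=B'_{1,0}\). We fix an
isomorphism from the cup product of \(X'\) to that of \(X\). It gives
surjections
\[
\alpha\colon U\to R_{1,0},\qquad \rho\colon S'_\kappa\to A_\kappa
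\]
such that, for \(v_1,v_2\in V'\), \(u\in B'_{1,-1}\) and \(b\in S'_{\kappa-1}\),
\begin{equation}\label{eq:exchange}
\alpha(v_1u)\rho(v_2b)=\alpha(v_2u)\rho(v_1b)\quad\text{in }R_{1,\kappa}.
\end{equation}
\end{situation}

\begin{theorem}\label{theorem:criterion}
In Situation~\textup{\ref{situation:setup}}, suppose that the elements
\begin{equation}\label{eq:quadric}
s=\rho(v_1b_1)\rho(v_2b_2)-\rho(v_2b_1)\rho(v_1b_2)\in A_{2\kappa}
\end{equation}
vanish for all \(v_1,v_2\in V'\) and \(b_1,b_2\in S'_{\kappa-1}\). Then
\(X\cong X'\). If \(\kappa\geq d_c\), the given isomorphism of cup products is
induced, up to a scalar on each factor, by a unique isomorphism \(X\to X'\).
\end{theorem}

We need two lemmas. The first is of a standard kind,
cf.~\cite{Terasoma,Konno,AsakuraSaito}. We include a proof because the exact
ranges matter.

\begin{lemma}\label{lemma:jacobian}
The Jacobian ring has the following properties.
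\begin{enumerate}
\item\label{item:cup} There are isomorphisms \(R_{1,0}\cong\HH^1(T_X)\) and
\(R_{1,\kappa}\cong\HH^1(\Omega^{m-1}_X)\) under which the cup product is
multiplication.
\item\label{item:duality} There is a linear form on \(R_{m,2\kappa}\) for which
the pairing \(R_{p,j}\times R_{m-p,2\kappa-j}\to\CC\) is perfect if \(0<p<m\)
and \(j\neq\kappa\), or if \(p=0\) and \(j<\kappa+m\). For \(p=0\) and
\(j=\kappa+m\) it has no kernel on the left.
\item\label{item:syzygies} Suppose that \(2\leq p\leq m\), or that \(p=1\) and
\(j<\kappa+m\). Then every relation \(\sum_a\xi_aJ_a=0\) in \(\Bb_{p,j}\) is a
combination of Koszul syzygies and the Euler syzygy.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the following vanishing for smooth complete
intersections~\cite[\S 8]{Flenner}:
\begin{equation}\label{eq:bott}
\begin{aligned}
\HH^q(\Omega_X^r(l))&=0 &&\text{if } 0<q<m,\ q+r\neq m,\ l\neq0,\\
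\HH^0(\Omega_X^r(l))&=0 &&\text{if } 0<r<m,\ l\leq r.
\end{aligned}
\end{equation}
Let \(\Tt\) be the kernel of the surjection \(V^*\otimes\OO_X(1)\to N\) given by
the Jacobian matrix. It has rank \(m+1\), and there are exact sequences
\[
0\to\wedge^p\Tt(j)\to\wedge^pV^*\otimes\OO_X(j+p)\to\cdots\to
V^*\otimes\Sym^{p-1}N(j+1)\to\Sym^pN(j)\to0
\]
compatible with products. The global sections of this resolution form the Koszul
complex of \(J_0,\ldots,J_n\) in bidegree \((p,j)\), and its terms have
cohomology only in degrees \(0\) and \(m\). So for \(q<m\) the group
\(\HH^q(\wedge^p\Tt(j))\) is the \((p-q)\)-th Koszul homology. In particular
\(R_{p,j}=\HH^p(\wedge^p\Tt(j))\) for \(p<m\). For \(p=m\) we get
\begin{equation}\label{eq:top}
R_{m,j}=\Ker\bigl(\HH^m(\wedge^m\Tt(j))\to\wedge^mV^*\otimes\HH^m(\OO_X(j+m))\bigr).
\end{equation}

Put \(l=j-\kappa\). The sheaf \(\wedge^p\Tt(j)\) is the sheaf of
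\((m+1-p)\)-forms of weight \(l\) on the punctured cone over \(X\). Contraction
with the Euler field \(e\) gives an exact sequence
\begin{equation}\label{eq:euler}
0\to\Omega_X^{m+1-p}(l)\to\wedge^p\Tt(j)\to\Omega_X^{m-p}(l)=\wedge^pT_X(j)\to0.
\end{equation}
For \(l\neq0\) it is split, as a sequence of sheaves of vector spaces, by
\(l^{-1}d\). For \(l=0\) its connecting maps are, up to a constant, the cup
product with the hyperplane class.

We obtain maps \(R_{p,j}\to\HH^p(\wedge^pT_X(j))\) for \(p\leq m\), which are
multiplicative up to sign. By~\eqref{eq:bott} they are isomorphisms for \(p<m\)
and \(j\neq\kappa\). The same holds for \((p,j)=(1,\kappa)\), since
\(\HH^1(\omega_X)=\HH^2(\omega_X)=0\). This proves~\eqref{item:cup}. Using the
linear form \(R_{m,2\kappa}\to\HH^m(\omega_X)\) and Serre duality, it also
proves~\eqref{item:duality} for \(0<p<m\).

Consider now the pairing of \(A_j=\HH^0(\Omega^m_X(l))\) with
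\(R_{m,2\kappa-j}\). By~\eqref{eq:top} and~\eqref{eq:euler}, its right kernel is
a subquotient of \(\HH^m(\Omega^1_X(-l))\). This group is dual to
\(\HH^0(\Omega_X^{m-1}(l))\), so it vanishes for \(l<m\). To find the left
kernel, view \(A_j\) as the space of \(m\)-forms of weight \(l\) on the cone
that are killed by contraction with \(e\). By the dual of~\eqref{eq:top}, a form
\(\omega\) in the left kernel comes from \(\wedge^mV\otimes A_{l-m}\). So
\(\omega=0\) if \(l<m\). If \(l=m\), then \(\omega\) has constant coefficients,
hence is closed, and \(m\omega=d\iota_e\omega=0\).

Assertion~\eqref{item:syzygies} says that the composition
\[
R_{p-1,j}\to\HH^{p-1}(\Omega_X^{m+1-p}(l))\to\HH^{p-1}(\wedge^p\Tt(j)),
\]
which is multiplication by the Euler syzygy, is onto. For \(l\neq0\) the first
map is onto by the splitting, and the second because
\(\HH^{p-1}(\Omega_X^{m-p}(l))=0\). For \(l=0\) the image of the first map is the
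primitive cohomology, and hard Lefschetz shows that the second map sends it onto
the target.
\end{proof}

\begin{lemma}\label{lemma:depth}
Let \(M\) be the graded \(S\)-module \(\bigoplus_jR_{1,j}\), and let \(k\geq1\).
\begin{enumerate}
\item\label{item:socle} No non-zero element of \(M\) of degree at most \(\kappa\)
is killed by \(V\).
\item\label{item:hom} We have \(\Hom_S(\mm^k,M)_j=M_j\) if \(j+k\leq\kappa\).
\item\label{item:ext} We have \(\Ext^1_S(\mm^k,M)_j=0\) if \(j+k<\kappa\).
\end{enumerate}
\end{lemma}

\begin{proof}
Filtering \(S/\mm^k\) by degree, we see that it suffices to prove
\(\Ext^i_S(\CC,M)_j=0\) for \(i\leq2\) and \(i+j\leq\kappa\). This group is the
\(i\)-th cohomology of the Koszul complex
\(\wedge^\bullet V^*\otimes M_{j+\bullet}\). Since \(m\geq3\),
Lemma~\ref{lemma:jacobian}\eqref{item:syzygies} shows that the complex
\[
0\to A\to V^*\otimes A(1)\to\textstyle\bigoplus_\nu A(d_\nu)\to M\to0
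\]
is exact in degrees at most \(\kappa+2\). Its first map is injective in all
degrees. By a diagram chase it is enough that
\[
\Ext^i_S(\CC,A)=\Ext^{i+1}_S(\CC,A)=\Ext^{i+2}_S(\CC,A)_j=0.
\]
The ring \(A\) is Gorenstein of dimension \(m+1\geq4\), so
\(\Ext^q_S(\CC,A)\) vanishes for \(q\leq m\) and is concentrated in degree
\(\kappa\) for \(q=m+1\). The latter case occurs only for \(i=2\), and then
\(j\leq\kappa-2\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:criterion}]
The surjection \(\rho\) maps \(X\) to the projective space of one-dimensional
quotients of \(S'_\kappa\). By hypothesis the image lies on the Veronese variety.
Since the Picard group of \(X\) is freely generated by \(\OO_X(1)\), there is a
linear map \(g\colon V'\to V\) such that \(\rho\) is induced by
\(\Sym^\kappa g\). If \(g(v)=0\), then \(v^\kappa\) vanishes on \(X'\), so
\(v=0\). We use \(g\) to identify \(S'\) with \(S\). Then \(\rho\) is the
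natural projection, and the ideals of \(X\) and \(X'\) agree in degree
\(\kappa\).

Let \(\Gamma=\bigoplus_jB_{1,j}=\bigoplus_iS(d_i)\), so that \(U=\Gamma_0\).
By~\eqref{eq:exchange} and Lemma~\ref{lemma:depth}\eqref{item:socle} we have
\(v_2\alpha(v_1u)=v_1\alpha(v_2u)\) in \(M_1\). The powers of \(\mm\) have linear
resolutions, so \(\alpha\) extends to an \(S\)-linear map from
\(\Gamma_{\geq0}=\bigoplus_i\mm^{d_i}(d_i)\) to \(M\). By
Lemma~\ref{lemma:depth}\eqref{item:hom} it extends to \(\Gamma\), and therefore
lifts to a graded endomorphism \(h\) of \(\Gamma\). The inverse isomorphism of
cup products gives an endomorphism \(h'\) in the same way. By
Lemma~\ref{lemma:depth}\eqref{item:socle}, the map \(h'h-\mathrm{id}\) sends each
\(y_i\) into \(\Ker(\Gamma\to M')\subset\mm\Gamma\). Hence \(h\) is invertible.

We now use the argument of Mather--Yau~\cite{MatherYau}, as
in~\cite{Donagi}. The connected group \(G=\Aut_S(\Gamma)\rtimes\mathrm{GL}(V)\),
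formed with graded automorphisms, acts on \(\Gamma_0\). Let \(\mathfrak g\) be
its Lie algebra, and put \(f=\sum y_if_i\) and \(f'=\sum y_if_i'\). The kernels
of the maps from \(\Gamma_0\) to \(R_{1,0}\) and \(R'_{1,0}\) are
\(\mathfrak gf\) and \(\mathfrak gf'\). So the element \(f''=h(f')\), which still
defines \(X'\), satisfies \(\mathfrak gf''=h(\mathfrak gf')=\mathfrak gf\).

Put \(f_\tau=(1-\tau)f+\tau f''\). Then \(\mathfrak gf_\tau\subset\mathfrak gf\),
with equality for \(\tau\) in a cofinite subset of \(\CC\) containing \(0\) and
\(1\). Also \(f''-f\in\mathfrak gf\), since \(\mathfrak g\) contains the scalars.
Thus we have a connected curve through \(f\) and \(f''\) that is everywhere
tangent to orbits of constant dimension. Such a curve lies in a single
orbit~\cite[Lem.~3.1]{Mather}, so \(X\cong X'\).

Finally let \(\kappa\geq d_c\). Then \(X=X'\), because both are cut out by their
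equations of degree \(\kappa\), and we may take \(f'=f\). By
Lemma~\ref{lemma:depth}\eqref{item:socle} the class of \(h(J_a)\) in \(M\) is
zero, so \(h(J_a)=\sum_b\theta_{ab}J_b\) in \(\Bb\) for constants
\(\theta_{ab}\). Apply \(h\) to the Euler syzygy.
Lemma~\ref{lemma:jacobian}\eqref{item:syzygies} shows that \((\theta_{ab})\) is a
scalar matrix. The \(J_a\) generate \(N(-1)\), so \(h\) acts on \(N\), and hence
on \(R_{1,0}\), as a scalar. Uniqueness holds because \(\omega_X\) is very ample.
\end{proof}

\section{Torelli theorems for complete intersections}
\label{sec:torelli}

We keep Situation~\ref{situation:setup} and verify the hypothesis of the
criterion.

\begin{theorem}\label{theorem:variational}
Suppose that \(d_c\leq m\) or \(\kappa\leq m\). Then \(X\cong X'\). If moreover
\(\kappa\geq d_c\), the given isomorphism of cup products is induced, up to a
scalar on each factor, by a unique isomorphism \(X\to X'\).
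\end{theorem}

\begin{observation}\label{observation:green}
Let \(v\in V'\) and \(u\in B'_{1,-1}\). Three applications
of~\eqref{eq:exchange} give
\begin{align*}
\alpha(vu)\rho(v_1b_1)\rho(v_2b_2)
&=\alpha(v_1u)\rho(vb_1)\rho(v_2b_2)\\
&=\alpha(v_2u)\rho(vb_1)\rho(v_1b_2)
=\alpha(vu)\rho(v_2b_1)\rho(v_1b_2).
\end{align*}
So each element \(s\) of~\eqref{eq:quadric} annihilates \(R_{1,0}\), and hence
\(R_{m,0}\). If \(\kappa\leq m\), then \(s=0\) by
Lemma~\ref{lemma:jacobian}\eqref{item:duality}, and
Theorem~\ref{theorem:criterion} applies. Until the end of the proof of
Theorem~\ref{theorem:variational} we therefore assume
\begin{equation}\label{eq:range}
d_c\leq m<\kappa.
\end{equation}
In particular \(\kappa\geq4\) and \(c\geq2\).
\end{observation}

\subsection*{Deformations of the Jacobian ideal}
Let \(\Phi\) be the space of tuples \(\varphi=(\varphi_0,\ldots,\varphi_n)\) of
the form
\[
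\varphi_a=\sum_bu_{ab}x_b,\qquad u_{ab}=-u_{ba}\in\Bb_{1,-2}.
\]
Fix \(\varphi\in\Phi\). Put \(\Lambda=\CC[[\lambda]]\) and
\(\Lambda_r=\Lambda/\lambda^r\), and set
\[
J^\lambda_a=J_a+\lambda\varphi_a,\qquad
R^\lambda=(\Bb\otimes\Lambda)/(J^\lambda_0,\ldots,J^\lambda_n),\qquad
R^{(r)}=R^\lambda/\lambda^r.
\]
The Euler syzygy \(\sum x_aJ^\lambda_a=0\) persists, and the ring \(A\) is not
deformed.

We work in the polynomial ring \(\Sym U\otimes S'\), writing \([t]\) for the
element \(t\in U\) in the first factor. Let \(L\) be the kernel of the
multiplication \(U\otimes S'\to\bigoplus_{j\geq0}B'_{1,j}\). The target is a sum
of shifted powers of \(\mm'\), so the \(S'\)-module \(L\) is generated by \(L_1\)
and has linear relations. The space \(L_1\) is spanned by the elements
\[
[v_1u]v_2-[v_2u]v_1,\qquad v_1,v_2\in V',\ u\in B'_{1,-1}.
\]

A \emph{lifting} is a linear map \(\pi\colon U\to\Bb_{1,0}\otimes\Lambda\) whose
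reduction to \(R_{1,0}\) is \(\alpha\). By Nakayama's lemma, \(\pi(U)\) generates
the \(\Lambda\)-module \(R^\lambda_{1,0}\). A lifting defines maps
\[
\ev\colon\Sym^pU\otimes S'_\kappa\to\Bb_{p,\kappa}\otimes\Lambda,\qquad
[t_1]\cdots[t_p]P\mapsto\pi(t_1)\cdots\pi(t_p)\rho(P).
\]
We say that \(\pi\) is \emph{compatible to order \(r\)} if \(\ev(L_\kappa)\)
vanishes in \(R^{(r)}\). By~\eqref{eq:exchange}, every lifting is compatible to
order \(1\). Note that \(\rho\) is not allowed to depend on \(\lambda\).

\begin{proposition}\label{proposition:lifting}
For every \(\varphi\in\Phi\) there is a lifting that is compatible to all orders.
\end{proposition}

The proof takes up this subsection and the next. We start with an exchange
property of monomials.

\begin{lemma}\label{lemma:graph}
Let \(\varepsilon\in\{0,1\}\), and let \(Y\in B_{p,j}\) be a monomial with
\(p\geq2\) and \(j+p\varepsilon\geq1\). Form the graph whose vertices are the
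monomials of bidegree \((1,-\varepsilon)\) dividing \(Y\), two vertices being
adjacent if their product divides \(Y\). This graph is connected. If \(p\geq3\),
any two vertices are joined by a path of even length.
\end{lemma}

\begin{proof}
A vertex involving \(y_i\) has degree \(d_i-\varepsilon\) in the variables \(x\).
So \(Y\) is a product of \(p\) vertices and of \(j+p\varepsilon\geq1\) further
variables \(x_a\). These \(p\) vertices are pairwise adjacent, and every \(y_i\)
dividing \(Y\) occurs in one of them. It thus suffices to join two vertices
involving the same \(y_i\) by a path of even length. We may assume that they
differ in a single factor \(x_a\). Then the quotient of \(Y\) by their least
common multiple is divisible by a vertex, which is adjacent to both.
\end{proof}

The case \(\varepsilon=0\) says that for \(p\geq2\) and \(j\geq1\) the Koszul
sequence
\begin{equation}\label{eq:presentation-B}
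\wedge^2B_{1,0}\otimes B_{p-2,j}\to B_{1,0}\otimes B_{p-1,j}\to B_{p,j}\to0
\end{equation}
is exact. Let \(I=\Ker(B\to R)\). If \(2(p-1)+j\geq d_c\), then
\(B_{p,j-d_i}=B_{1,0}B_{p-1,j-d_i}\) for all \(i\), and hence
\(I_{p,j}=B_{1,0}I_{p-1,j}\). In that case
\begin{equation}\label{eq:presentation-R}
\wedge^2R_{1,0}\otimes R_{p-2,j}\to R_{1,0}\otimes R_{p-1,j}\to R_{p,j}\to0
\end{equation}
is exact as well. By~\eqref{eq:range}, this applies to \((p,j)=(2,\kappa)\) and
\((m,\kappa-2)\).

\begin{lemma}\label{lemma:flat}
Let \(\pi\) be a lifting and let \(r\geq1\).
\begin{enumerate}
\item\label{item:free} For \((p,j)\) as in
Lemma~\textup{\ref{lemma:jacobian}\eqref{item:syzygies}}, the
\(\Lambda\)-module \(R^\lambda_{p,j}\) is free. Every relation
\(\sum\xi_aJ_a^\lambda=0\) in \(\Bb_{p,j}\otimes\Lambda_r\) is a combination of
Koszul syzygies and the Euler syzygy.
\item\label{item:annihilator} If \(j\leq\kappa+m\), an element of
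\(A_j\otimes\Lambda_r\) that annihilates \(R^{(r)}_{m,2\kappa-j}\) is zero.
\item\label{item:nosocle} An element of \(R^{(r)}_{1,\kappa+2}\) that annihilates
\(\pi(U)\) is zero.
\item\label{item:symmetrizer} Let \(\psi\colon U\to R^{(r)}_{1,\kappa+2}\) be
linear with \(\pi(t)\psi(t')=\pi(t')\psi(t)\) for all \(t,t'\). Then
\(\psi(t)=\pi(t)\zeta\) for some \(\zeta\in A_{\kappa+2}\otimes\Lambda_r\).
\end{enumerate}
\end{lemma}

\begin{proof}
The Koszul and Euler syzygies, followed by \(\xi\mapsto\sum\xi_aJ_a^\lambda\),
form a three-term complex of finite free \(\Lambda\)-modules. It is exact in the
middle modulo \(\lambda\). Hence its cokernel is free and it stays exact after
any base change. This is~\eqref{item:free}.

For \(r=1\), assertion~\eqref{item:annihilator} is part of
Lemma~\ref{lemma:jacobian}\eqref{item:duality}. By the same duality,
\eqref{item:nosocle} follows from
\(R_{m-1,\kappa-2}=R_{1,0}R_{m-2,\kappa-2}\). It implies that the map \(\psi\)
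in~\eqref{item:symmetrizer} factors through \(R_{1,0}\), and
then~\eqref{item:symmetrizer} is dual to~\eqref{eq:presentation-R} with
\((p,j)=(m,\kappa-2)\).

For general \(r\), note that \(R^\lambda_{m,2\kappa}\),
\(R^\lambda_{1,\kappa+2}\) and \(R^\lambda_{2,\kappa+2}\) are free. So we can
apply the case \(r=1\) to the lowest-order term in \(\lambda\).
In~\eqref{item:symmetrizer} we subtract the resulting solution and repeat.
\end{proof}

\subsection*{Products of two relations}
Let \(\pi\) be compatible to order \(r\), and let \(1\leq p\leq3\). For
\(\Xi\in\Sym^{p-1}U\cdot L_\kappa\) we can write
\(\ev(\Xi)=\sum\xi_aJ^\lambda_a\) modulo \(\lambda^r\). Put
\[
\delta(\Xi)=(x_a\xi_b-x_b\xi_a)_{a,b}\in\wedge^2V^*\otimes R^{(r)}_{p-1,\kappa+2}.
\]
By Lemma~\ref{lemma:flat}\eqref{item:free} this does not depend on the choice of
\(\xi\). Consequently \(\delta\) is linear, and
\(\delta([t]\Xi)=\pi(t)\delta(\Xi)\) when \(p\leq2\). The next lemma is the main
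step.

\begin{lemma}\label{lemma:products}
We have \(\delta(\mu\nu P)=0\) for all \(\mu,\nu\in L_1\) and
\(P\in S'_{\kappa-2}\).
\end{lemma}

\begin{proof}
Fix \(P\) and \(v_1,\ldots,v_4\in V'\). For \(u,u'\in B'_{1,-1}\) put
\begin{gather*}
\mu(u)=[v_1u]v_2-[v_2u]v_1,\qquad \nu(u')=[v_3u']v_4-[v_4u']v_3,\\
\beta(u,u')=\delta\bigl(\mu(u)\nu(u')P\bigr)\in\wedge^2V^*\otimes R^{(r)}_{1,\kappa+2}.
\end{gather*}
We must show that the bilinear map \(\beta\) is zero.

\textbf{Step 1.} \emph{The element \(\pi(t)\beta(u,u')\) depends only on the
product \(tuu'\in B'_{3,-2}\).}
Let \(Q=\Ker(\Sym^2U\to B'_{2,0})\). By~\eqref{eq:presentation-B} with
\((p,j)=(2,\kappa)\), we have \(Q\cdot S'_\kappa\subset U\cdot L_\kappa\). So the
image of \(Q\) in \(R^{(r)}_{2,0}\) annihilates \(A_\kappa\), and hence
\(A_{\kappa+2}\). It follows that \(\delta(Q\cdot L_\kappa)=0\).

For \(v\in V'\) and \(u_1,u_2\in B'_{1,-1}\), the element
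\([vu_1]\mu(u_2)-[vu_2]\mu(u_1)\) lies in \(Q\otimes V'\). Its product with
\(\nu(u')P\) lies in \(Q\cdot L_\kappa\). Therefore
\[
\pi(vu_1)\beta(u_2,u')=\pi(vu_2)\beta(u_1,u').
\]
Let \(t,u,u'\) be monomials. Lemma~\ref{lemma:graph} with
\((p,j,\varepsilon)=(2,-1,1)\) shows that \(\pi(t)\beta(u,u')\) depends only on
the pair \((tu,u')\). By symmetry it depends only on \((u,tu')\). The last
assertion of Lemma~\ref{lemma:graph}, with \((p,j,\varepsilon)=(3,-2,1)\), now
gives the claim.

\textbf{Step 2.} \emph{Construction of a twisted vector field.}
By Step~1 and Lemma~\ref{lemma:flat}\eqref{item:nosocle}, the map \(\beta\)
factors through a linear map on \(B'_{2,-2}\), which we also call \(\beta\). Fix
\(w\in B'_{1,-2}\). Step~1 gives \(\pi(t)\beta(t'w)=\pi(t')\beta(tw)\), so by
Lemma~\ref{lemma:flat}\eqref{item:symmetrizer}
\[
\beta(tw)=\pi(t)\zeta\quad(t\in U)\qquad\text{for some }
\zeta\in\wedge^2V^*\otimes A_{\kappa+2}\otimes\Lambda_r.
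\]
The products \(tw\) span \(B'_{2,-2}\), since all \(d_i\geq2\). So it suffices to
prove \(\zeta=0\).

Let \(e=(x_0,\ldots,x_n)\in V^*\otimes A_1\). The values of \(\delta\) have the
form \(e\wedge\xi\), so \(\pi(U)\) annihilates \(e\wedge\zeta\). The components
of \(e\wedge\zeta\) have degree \(\kappa+3\leq\kappa+m\), and
\(B_{m,\kappa-3}=B_{1,0}B_{m-1,\kappa-3}\). Hence \(e\wedge\zeta=0\) by
Lemma~\ref{lemma:flat}\eqref{item:annihilator}. Since \(\Ext^2_S(\CC,A)=0\), we
get
\[
\zeta=e\wedge\eta,\qquad\eta\in V^*\otimes A_{\kappa+1}\otimes\Lambda_r.
\]

\textbf{Step 3.} \emph{The field \(\eta\) is a syzygy.}
Write \(J^\lambda_a=\sum_iy_iJ_{ai}\) with \(J_{ai}\in A\otimes\Lambda\). Then
\(\sum_ax_aJ_{ai}=0\). Apply the derivation \(\partial/\partial y_i\) of
\(\Bb\otimes\Lambda_r\) to an identity
\[
\ev\bigl(\mu(u)\nu(u')P\bigr)=\sum_a\xi_aJ^\lambda_a.
\]
The values of \(\rho\) do not involve the variables \(y\). So, by the Leibniz
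rule, the derivative of the left side is a combination of elements
\(\ev(\mu(u)vP)\) and \(\ev(\nu(u')vP)\) with \(v\in V'\). These vanish in
\(R^{(r)}\). Therefore \(\sum_a\xi_aJ_{ai}=0\) in \(R^{(r)}\), and every value of
\(\beta\) satisfies \(\sum_b\beta_{ab}J_{bi}=0\).

Put \(\theta_i=\sum_b\eta_bJ_{bi}\in A_{\kappa+d_i}\otimes\Lambda_r\). Applying
the last identity to \(\beta(tw)=\pi(t)\,e\wedge\eta\), we obtain
\[
\pi(t)\,x_a\theta_i=0\quad\text{in }R^{(r)}\qquad\text{for all }t\in U
\text{ and all }a.
\]
Since \(\kappa>d_i\), we have
\(B_{m,\kappa-d_i}=V\cdot B_{1,0}\cdot B_{m-1,\kappa-d_i-1}\). Since
\(d_i\leq m\), Lemma~\ref{lemma:flat}\eqref{item:annihilator} gives
\(\theta_i=0\). Thus \(\sum_b\eta_bJ_b^\lambda=0\) in
\(\Bb_{1,\kappa}\otimes\Lambda_r\). There are no Koszul syzygies in this
bidegree, so \(\eta\) is a multiple of \(e\) by
Lemma~\ref{lemma:flat}\eqref{item:free}. Hence \(\zeta=0\).
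\end{proof}

The next lemma concerns \(X'\) alone. It will remove the obstruction to
increasing the order of compatibility.

\begin{lemma}\label{lemma:coboundary}
Let \(o\colon L_\kappa\to R'_{1,\kappa}\) be a linear map such that
\begin{equation}\label{eq:cocycle}
v_3u'\cdot o(\mu v_4P)=v_4u'\cdot o(\mu v_3P)\quad\text{in }R'_{2,\kappa}
\end{equation}
for all \(\mu\in L_1\), \(v_3,v_4\in V'\), \(u'\in B'_{1,-1}\) and
\(P\in S'_{\kappa-2}\). Then there is a linear map
\(\gamma\colon U\to R'_{1,0}\) such that
\(o\bigl(\sum[t_k]P_k\bigr)=\sum\gamma(t_k)P_k\) on \(L_\kappa\).
\end{lemma}

\begin{proof}
We have \(B'_{m-1,\kappa-1}=B'_{1,-1}B'_{m-2,\kappa}\). So
Lemma~\ref{lemma:jacobian}\eqref{item:duality} allows us to cancel \(u'\), and
\(v_3\,o(\mu v_4P)=v_4\,o(\mu v_3P)\) in \(M'_{\kappa+1}\). For fixed \(\mu\), the
map \(b\mapsto o(\mu b)\) on \(S'_{\kappa-1}\) therefore extends to a homomorphism
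\((\mm')^{\kappa-1}\to M'\) of degree \(1\). By
Lemma~\ref{lemma:depth}\eqref{item:hom} there is a unique
\(\sigma(\mu)\in M'_1\) with \(o(\mu b)=\sigma(\mu)b\).

Suppose that \(\sum\mu_kv_k=0\) in \(L_2\). Then \(\sum\sigma(\mu_k)v_k\) is killed
by \(S'_{\kappa-2}\), so it vanishes by
Lemma~\ref{lemma:depth}\eqref{item:socle}. Hence \(\sigma\) extends to a
homomorphism \(L\to M'\) of degree \(0\), which equals \(o\) on \(L_\kappa\). The
obstruction to extending it to \(U\otimes S'\) lies in
\(\bigoplus_i\Ext^1_{S'}((\mm')^{d_i},M')_{-d_i}\). This group is zero by
Lemma~\ref{lemma:depth}\eqref{item:ext}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:lifting}]
Let \(\pi\) be compatible to order \(r\geq1\). It suffices to make it compatible
to order \(r+1\) by adding a multiple of \(\lambda^r\). For \(\ell\in L_\kappa\)
write
\[
\ev(\ell)=\sum_a\xi_a(\ell)J^\lambda_a+\lambda^r\tilde o(\ell)
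\quad\text{in }\Bb_{1,\kappa}\otimes\Lambda,
\]
with \(\xi_a\) and \(\tilde o\) linear in \(\ell\). Let
\(o\colon L_\kappa\to R_{1,\kappa}\) be the reduction of \(\tilde o\).
Differentiating with respect to \(\lambda\), we find
\begin{equation}\label{eq:derivative}
r\lambda^{r-1}\tilde o(\ell)=\frac{d}{d\lambda}\ev(\ell)-\sum_a\xi_a(\ell)\varphi_a
\quad\text{in }R^{(r)}_{1,\kappa}.
\end{equation}

Let \(\mu=[v_1u]v_2-[v_2u]v_1\), \(\nu=[v_3u']v_4-[v_4u']v_3\) and
\(P\in S'_{\kappa-2}\). Multiply~\eqref{eq:derivative} for \(\ell=\mu v_4P\) by
\(\pi(v_3u')\), multiply it for \(\ell=\mu v_3P\) by \(\pi(v_4u')\), and subtract.
Since \(\rho\) is constant, the first term on the right contributes
\[
\frac{d\pi(v_1u)}{d\lambda}\,\ev(\nu v_2P)-\frac{d\pi(v_2u)}{d\lambda}\,\ev(\nu v_1P),
\]
which is zero in \(R^{(r)}\). The second term contributes
\(-\sum\xi_a\varphi_a\), where \(\xi\) satisfies
\(\ev(\mu\nu P)=\sum\xi_aJ^\lambda_a\) modulo \(\lambda^r\). By the definition of
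\(\Phi\) this equals \(\sum_{a<b}u_{ab}\,\delta(\mu\nu P)_{ab}\), which is zero by
Lemma~\ref{lemma:products}. The module \(R^\lambda_{2,\kappa}\) is free, so we
conclude that
\[
\alpha(v_3u')\,o(\mu v_4P)=\alpha(v_4u')\,o(\mu v_3P)\quad\text{in }R_{2,\kappa}.
\]

By~\eqref{eq:presentation-R} with \((p,j)=(2,\kappa)\), the isomorphism of cup
products identifies \(R'_{p,\kappa}\) with \(R_{p,\kappa}\) for \(p\leq2\),
compatibly with the action of \(R'_{1,0}\cong R_{1,0}\). Under this
identification the last equation is~\eqref{eq:cocycle}. So
Lemma~\ref{lemma:coboundary} gives \(\gamma\colon U\to R_{1,0}\) with
\(o(\sum[t_k]P_k)=\sum\gamma(t_k)\rho(P_k)\). Lift it to
\(\tilde\gamma\colon U\to\Bb_{1,0}\). Then \(\pi-\lambda^r\tilde\gamma\) is
compatible to order \(r+1\).
\end{proof}

\subsection*{Degeneration at one point}
Let \(W\to X\) be the projective bundle of rank one quotients of \(N\), with
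tautological line bundle \(\mathcal L\). It has dimension \(n-1\), and
\(\Bb_{p,j}=\HH^0(W,\mathcal L^p(j))\). Let \(\Theta\) be the pullback of
\(T_{\PP^n}\) to \(W\). For \(\varphi\in\Phi\), the expression
\(\sum_a(J_a+\varphi_a)dx_a\) is a section of the rank \(n\) bundle
\(\Theta^*\otimes\mathcal L\). We denote it by \(J+\varphi\).

\begin{proposition}\label{proposition:degeneration}
For a general point \(z\in W\) there is \(\varphi\in\Phi\) such that the ideal
\((J_0+\varphi_0,\ldots,J_n+\varphi_n)\) contains every element of
\(\Bb_{m,2\kappa}\) that vanishes at \(z\).
\end{proposition}

\begin{proof}
We first find \(\varphi\) for which the zero scheme of \(J+\varphi\) is the
reduced point \(z\). The space \(\Phi\) is spanned by the sections
\(u(v\,dv'-v'\,dv)\) with \(u\in\HH^0(\mathcal L(-2))\) and \(v,v'\in V\). Both
\(\mathcal L(-2)\) and \(\Omega^1_{\PP^n}(2)\) are globally generated, so \(\Phi\)
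generates \(\Theta^*\otimes\mathcal L\). Hence
\[
Z=\{(z,\varphi)\in W\times\Phi\mid (J+\varphi)(z)=0\}
\]
is an affine bundle over \(W\).

Fix \(z\), and let \(W_z\) be the fiber through \(z\) of the morphism defined by
\(\mathcal L(-2)\). This morphism embeds the fibers of \(W\to X\). So \(W_z\) maps
injectively to \(X\), and \(\dim W_z\leq m<n-1\). Consider the elements of
\(\Phi\) that vanish at \(z\). At a point outside \(W_z\) they span the whole
fiber of \(\Theta^*\otimes\mathcal L\), as one sees by taking \(u(z)=0\). At a
point of \(W_z\) other than \(z\) they span a subspace of dimension at least
\(n-1\), as one sees by taking \(v(z)=v'(z)=0\). By a dimension count, a general
section \(J+\varphi\) vanishing at \(z\) has no other zero. Thus \(Z\to\Phi\) is
generically injective, and hence generically unramified. A general point
\((z,\varphi)\) of \(Z\) has the required property.

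Let \(\mathcal K\) be the Koszul complex of \(J+\varphi\), twisted so that
\[
\mathcal K^{-i}=\wedge^i\Theta\otimes\mathcal L^{m-i}(2\kappa),\qquad 0\leq i\leq n.
\]
Then \(\mathcal K^{-n}=\omega_W\). The other terms have no higher cohomology. For
\(m<i<n\) this holds because \(-c<m-i<0\). For \(i\leq m\) it follows from the
resolution
\[
0\to\OO\to V^*\otimes\OO(1)\to\cdots\to\wedge^iV^*\otimes\OO(i)\to\wedge^i\Theta\to0,
\]
since \(\OO_X(j)\) has no higher cohomology for \(j>\kappa\). Let \(C\) be the
quotient of \(\Bb_{m,2\kappa}\) by the ideal in the statement. It is the cokernel
of \(\HH^0(\mathcal K^{-1})\to\HH^0(\mathcal K^0)\). We obtain an exact sequence
\[
\mathbf H^{-1}(\mathcal K)\to\HH^{n-1}(\omega_W)\to C\to\mathbf H^0(\mathcal K).
\]
The cohomology sheaves of \(\mathcal K\) are supported at \(z\). So
\(\mathbf H^0(\mathcal K)\cong\CC\), and the last map is evaluation at \(z\). By
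the self-duality of the Koszul complex, the first map is Serre dual to
\[
\HH^0(\OO_W)\to\mathbf H^0\bigl(\mathcal K\otimes\mathcal L^{-m}(-2\kappa)\bigr)\cong\CC.
\]
This is again evaluation at \(z\), so it is injective. Hence the first map is
onto, and evaluation at \(z\) is injective on \(C\).
\end{proof}

We can now combine the two propositions.

\begin{proof}[Proof of Theorem~\ref{theorem:variational}]
By Observation~\ref{observation:green} we may assume~\eqref{eq:range}. By
Theorem~\ref{theorem:criterion} it suffices to show that each element \(s\)
of~\eqref{eq:quadric} vanishes. Suppose that \(s\neq0\). Choose \(z\) and
\(\varphi\) as in Proposition~\ref{proposition:degeneration} with \(s(z)\neq0\),
and choose \(t\in\Bb_{1,0}\) with \(t(z)\neq0\). Consider the linear map
\[
(\Bb_{m-1,2\kappa+1})^{\oplus(n+1)}\oplus\CC\to\Bb_{m,2\kappa},\qquad
(\xi,\tau)\mapsto\sum_a\xi_a(J_a+\lambda\varphi_a)+\tau st^m,
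\]
whose matrix is polynomial in \(\lambda\). It is onto for \(\lambda=1\), and
therefore onto over the field \(\CC((\lambda))\).

On the other hand, Proposition~\ref{proposition:lifting} gives a lifting \(\pi\)
that satisfies~\eqref{eq:exchange} in \(R^\lambda\). The computation in
Observation~\ref{observation:green} then shows that \(s\) annihilates
\(R^\lambda_{1,0}\). So \(st^m=0\) in \(R^\lambda\), and the cokernel of our map
over \(\Lambda\) is \(R^\lambda_{m,2\kappa}\). This module is free by
Lemma~\ref{lemma:flat}\eqref{item:free} and non-zero by
Lemma~\ref{lemma:jacobian}\eqref{item:duality}, a contradiction.
\end{proof}

\begin{theorem}\label{theorem:consequences}
Fix a type with \(m\geq3\), \(\kappa\geq1\) and \(\min(d_c,\kappa)\leq m\).
\begin{enumerate}
\item If \(\kappa\geq d_c\), then for every smooth \(X\) the natural map
\[
\Aut(X)\to\mathrm{PGL}(\HH^1(T_X))\times\mathrm{PGL}(\HH^0(\omega_X))
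\]
is an isomorphism onto the stabilizer of the kernel of the cup product.
\item Let \(X\) be very general and let \(X'\) be smooth of the same type. If the
Hodge structures \(\HH^m(X,\QQ)_{\mathrm{prim}}\) and
\(\HH^m(X',\QQ)_{\mathrm{prim}}\) are isomorphic, then \(X\cong X'\).
\end{enumerate}
\end{theorem}

\begin{proof}
The first assertion is the case \(X'=X\) of Theorem~\ref{theorem:variational}.
The second follows by the usual passage from variational to generic
Torelli~\cite{Donagi,CDT,Voisin}, which we recall.

The Kuranishi spaces are smooth and parameterize complete intersections, since
\(\HH^0(N)\to\HH^1(T_X)\) is onto. Their period maps are immersions, by
Lemma~\ref{lemma:depth}\eqref{item:socle}. Cover the moduli space by countably
many contractible Kuranishi spaces \(D_i\) on which the period map is an
embedding. Fix \(i,j\) and a linear isomorphism between the rational primitive
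cohomology groups over \(D_i\) and \(D_j\). There are countably many such
choices. For each, the locus in \(D_i\times D_j\) where this isomorphism respects
the Hodge structures is closed analytic, and it projects injectively to both
factors.

By~\cite{CDK} these Hodge loci are algebraic. So a very general \(X\) avoids the
images of all components of dimension less than \(\dim D_i\). For such \(X\), the
locus through \((X,X')\) identifies the germs of the two period maps. Taking
differentials gives an isomorphism of cup products, and
Theorem~\ref{theorem:variational} applies.
\end{proof}

\begin{remark}\label{remark:limits}
The essential use of the bound \(d_c\leq m\) is in Step~3 of
Lemma~\ref{lemma:products}. For \(d_i>m\), the element \(\theta_i\) could a priori
be a non-zero combination of maximal minors of the Jacobian matrix, and we do not
know how to exclude this. The assumption \(m\geq3\) enters, among other places,
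in Step~2. Characteristic zero is needed in particular to divide by \(r\)
in~\eqref{eq:derivative}.
\end{remark}

\end{document}
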